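\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Sym}{Sym}

\title[Deformation equivalent complete intersections]{Deformation equivalent complete intersection surfaces of different multidegrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
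We show that the multidegree of a smooth complete intersection surface of general type is not a deformation invariant, in projective space, in an Abelian variety, or in any other ambient manifold of dimension at least eight. One connected component of the moduli space of surfaces can contain arbitrarily many irreducible components whose general members are complete intersections.

For a class of multidegrees which differ by powers of two, we prove that the numerical invariants are the only obstruction to deformation equivalence, once common equations are added.
\end{abstract}

\maketitle

\section{Introduction}

Complete intersections are the most accessible projective manifolds, and their small deformations have long been understood. By a theorem of Sernesi \cite{Se}, a small deformation of a smooth complete intersection of dimension at least two in $\PP^N$, other than a K3 surface, is a complete intersection of the same multidegree. So each multidegree of surfaces of general type gives one irreducible component of the Gieseker moduli space.

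Deformations in the large are much harder to control. Mori \cite{Mo} observed that a hypersurface of composite degree specializes to a smooth covering of a hypersurface of lower degree. Catanese and Lee \cite{CL1}, \cite{CL2} iterated this construction in order to describe the deformation class of an ample hypersurface in an Abelian variety. For such a hypersurface the discrete datum, its polarization type, can be read off from the topology.

In higher codimension the topology no longer determines the discrete datum. Libgober and Wood \cite{LW} found homeomorphic complete intersection surfaces lying in irreducible components of different dimensions, and Br\"uckmann \cite{Br} found arbitrarily many. Some homeomorphic pairs are separated by the divisibility of the canonical class \cite{Eb}. There remains the basic question: when all the numerical invariants agree, do different multidegrees give different \emph{connected} components?

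Results on related surfaces suggest that they do. For iterated double covers of the plane \cite{Ma} and for bidouble covers of the quadric \cite{CW}, the branch degrees are deformation invariants under hypotheses which keep these degrees far apart. In the other direction, Peters and Sterk \cite{PS} studied common specializations of complete intersections of quadrics and complete intersections on Segre varieties, and DeVleming, Li and Torres \cite{DLT} found a smooth limit of surfaces of bidegree $(3,7)$ which is not a complete intersection. Apart from curves and K3 surfaces, we know of no earlier deformation equivalence between complete intersections of different multidegrees.

In this paper we answer the question negatively. For instance, the smooth surfaces in $\PP^8$ of multidegrees
$$ (14,14,17,26,32,32) \qquad \text{and} \qquad (13,16,16,28,28,34) $$
are deformation equivalent.

We work over $\CC$. Let $Z$ be a projective manifold of dimension $r+2$, with an ample and globally generated divisor $H$. For a sequence $d=(d_1,\dots,d_r)$ of positive integers, $X_Z(d)$ denotes a smooth complete intersection of divisors in $|d_1H|,\dots,|d_rH|$. Its deformation type does not depend on the divisors chosen. For $Z=\PP^{r+2}$ we write $X(d)$. A \emph{simple tridouble plane of type} $b=(b_1,b_2,b_3)$ is a smooth $(\ZZ/2)^3$-cover of $\PP^2$ given by equations $w_k^2=g_k$, with $\deg g_k=2b_k$.

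\begin{thm}\label{main}
Let $a,a'$ be triples of integers with the same sum and the same sum of squares. There is an integer $m_0$ such that, for $m\geq m_0$, the triples
$$b=a+(m,m,m), \qquad b'=a'+(m,m,m)$$
have the following properties.
\begin{enumerate}
\item The simple tridouble planes of types $b$ and $b'$ are deformation equivalent.
\item For every sequence $e=(e_1,\dots,e_l)$, $l\geq 0$, and every $(Z,H)$ as above of dimension $8+l$, the surfaces
$$X_Z(2b,b',e) \qquad\text{and}\qquad X_Z(2b',b,e)$$
are deformation equivalent.
\end{enumerate}
For $a=(0,3,3)$ and $a'=(1,1,4)$ one can take $m_0=13$.
\end{thm}

The hypothesis on $a,a'$ says exactly that the surfaces in (1) have the same Chern numbers, so it is also necessary.

\begin{cor}\label{many}
For every $k$, some connected component of the moduli space of surfaces of general type contains $2^k$ irreducible components whose general members are complete intersections in $\PP^{6k+2}$, with pairwise different multidegrees.
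\end{cor}

We also obtain a classification up to the addition of common equations.

\begin{thm}\label{stable}
Let $d,d'$ be multidegrees of the same length, with all entries at least $13$ and with the same number of odd entries. Assume that each ratio $d_i/d'_i$ is an integral power of $2$. Then the following are equivalent:
\begin{enumerate}
\item $\prod d_i=\prod d_i'$, \ $\sum d_i=\sum d'_i$ \ and \ $\sum d_i^2=\sum d_i'^2$;
\item $X(d,e)$ and $X(d',e)$ are deformation equivalent for some $e$.
\end{enumerate}
\end{thm}

Mori's construction reduces everything to simple tridouble planes. These are built from the split bundle $F=\bigoplus\hol(b_k)$, and their equations depend on the splitting. The key step, Theorem \ref{key}, shows that when the $b_k$ are close to one another, a simple tridouble plane is deformation equivalent to a double cover of a quadruple plane. This new surface is defined in terms of $F$ alone, and it makes sense for bundles which do not split. We can therefore deform $F$, and arrive at a different split bundle.

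\section{Complete intersections and coverings of the plane}

\begin{defin}
A \textbf{covering} is a finite morphism $X\ra\PP^2$ with $X$ smooth of pure dimension two. A \textbf{family of coverings} is a finite morphism $\sX\ra\PP^2\times T$, where $T$ is an irreducible variety and $\sX\ra T$ is smooth of relative dimension two. We write $\approx$ for the equivalence relation generated by being fibres of one family of coverings.
\end{defin}

Let $b$ be a triple of positive integers. Let $W$ be the total space of $\bigoplus_k\hol_{\PP^2}(b_k)$, with tautological coordinates $w_k\in H^0(W,\hol(b_k))$. Consider the equations
\begin{equation}\label{natural}
w_k^2+\sum_{l=1}^3 h_{kl}w_l=g_k \qquad (k=1,2,3),
\end{equation}
where $h_{kl}$ and $g_k$ are forms of degrees $2b_k-b_l$ and $2b_k$. They always define a scheme which is finite and flat of degree $8$ over $\PP^2$. The smooth ones are parametrized by an open subset of a vector space, and they include the simple tridouble planes of type $b$. So they lie in a single $\approx$-class, which we call $T(b)$.

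\begin{prop}\label{reduction}
If $T(b)=T(b')$, then $X_Z(2b,b',e)$ and $X_Z(2b',b,e)$ are deformation equivalent, for all $Z,H,e$ as in Theorem \ref{main}.
\end{prop}

\begin{proof}
Let $V=X_Z(b,b',e)$. Write $\sigma_1,\sigma_2,\sigma_3$ for its equations of degrees $b_1,b_2,b_3$, and $\tau$ for the remaining ones. Choose general $g_k\in H^0(Z,2b_kH)$. Following Mori, consider in the total space of $\bigoplus\hol_Z(b_kH)$ the equations
$$ \sigma_k=t\,w_k,\qquad w_k^2=g_k,\qquad \tau=0 \qquad (t\in\CC).$$
They define a scheme which is finite over $Z\times\CC$. For $t=0$ we get a smooth cover $V_b=\{w_k^2=g_k\}$ of $V$, so the family is smooth near $t=0$. For $t\neq 0$ we get $\{\sigma_k^2=t^2g_k,\ \tau=0\}\subset Z$. Hence $X_Z(2b,b',e)$ is deformation equivalent to $V_b$, and likewise $X_Z(2b',b,e)$ to $V_{b'}$. The deformation type of $V_b$ is the same for all $g_k\in H^0(V,2b_kH)$ which give a smooth cover.

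Three general sections of $H$ define a finite morphism $V\ra\PP^2$. By assumption, a finite chain of families of coverings joins a simple tridouble plane of type $b$ to one of type $b'$. Mark the finitely many fibres at which these families begin and end. Compose $V\ra\PP^2$ with a general automorphism of $\PP^2$. By Kleiman's transversality theorem, all marked fibres then have smooth pull-back to $V$.

A family of coverings is flat over $\PP^2\times T$, so its pull-back to $V\times T$ is flat and projective over $T$. It is smooth over an open subset of $T$ containing the marked points, and this subset is connected. Thus $V_b$ and $V_{b'}$ are deformation equivalent.
\end{proof}

\section{Double covers of quadruple planes}

Let $F$ be a vector bundle of rank three on $\PP^2$. We set
$$\kappa=c_1(F),\qquad \nu_1=\lceil\kappa/2\rceil,\qquad \nu_2=\lfloor\kappa/2\rfloor,\qquad S=\Sym^2F .$$
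Let $\pi:\PP(F)\ra\PP^2$ be the projective bundle, with tautological class $\zeta$, so that $\pi_*\hol(\zeta)=F$. From now on $H$ denotes the pull-back of a line, unless stated otherwise.

A pair $q=(q_1,q_2)$ with $q_i\in H^0(S(-\nu_i))$ defines a subscheme
$$Y_q=\{q_1=q_2=0\}\subset\PP(F).$$
This is the description of quadruple covers by pencils of conics, as in Casnati and Ekedahl \cite{CE}. If $q_1,q_2$ are linearly independent at every point of $\PP^2$, we define a bundle $\sK_q$ of rank four by
\begin{equation}\label{Kq}
0\ra \sK_q\ra S^*(\kappa)\xrightarrow{(q_1,q_2)}\hol(\nu_2)\oplus\hol(\nu_1)\ra 0 .
\end{equation}

Suppose that $Y=Y_q$ is finite over $\PP^2$. It is then flat of degree four. Adjunction gives
\begin{equation}\label{omega}
\omega_{Y/\PP^2}=\hol_Y(\zeta).
\end{equation}
The Koszul complex of $q$ gives
\begin{equation}\label{push}
\pi_*\hol_Y/\hol\cong F^*,\qquad \pi_*\hol_Y(2\zeta)\cong S/(\hol(\nu_1)\oplus\hol(\nu_2)).
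\end{equation}
Put
$$L=\hol_Y(\kappa H-\zeta)=\omega_{Y/\PP^2}(\kappa H-2\zeta).$$
By duality for the finite morphism $\pi$ we have $\pi_*L\cong\sK_q$.

\begin{defin}
The pair $q$ is \textbf{good} if
\begin{itemize}
\item[(i)] $Y_q$ is smooth and finite over $\PP^2$;
\item[(ii)] $\sK_q$ is globally generated and $H^1(\sK_q)=0$.
\end{itemize}
The bundle $F$ is \textbf{admissible} if a good pair exists and, for $i=1,2$, the bundle $S(-\nu_i)$ is globally generated with $H^1(S(-\nu_i))=0$.
\end{defin}

\begin{remark}\label{open}
If both $S(-\nu_i)$ are globally generated, then a general $q$ satisfies (i). Smoothness follows from Bertini's theorem. Finiteness holds because the pairs of ternary quadratic forms with infinitely many common zeros in $\PP^2$ have codimension four. Condition (ii) is open among pointwise independent pairs. So a good pair exists as soon as one pointwise independent pair satisfies (ii).
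\end{remark}

For a good pair, $L$ is globally generated and $H^1(Y_q,L)=0$. A section of $L^2$ with smooth zero divisor defines a double cover of $Y_q$ inside the total space of $L$. This is a covering of $\PP^2$ of degree eight.

\begin{prop}\label{invariance}
If $F$ is admissible, then all these coverings, for all good pairs, lie in one $\approx$-class $D(F)$. If two admissible bundles $F_0,F_1$ are fibres of a vector bundle $\sF$ on $\PP^2\times T$, where $T$ is a smooth connected affine curve, then $D(F_0)=D(F_1)$.
\end{prop}

\begin{proof}
For fixed $q$, the sections of $L^2$ with smooth zero divisor form an open subset of a vector space. So the class depends at most on $(F,q)$.

Let $q^0,q^1$ be good pairs for the fibres of $\sF$ over two distinct points $t_0,t_1$. We allow $\sF$ to be constant, so that the first assertion is included. Since $T$ is affine, the vanishing of $H^1(S(-\nu_i))$ at $t_0$ and $t_1$ implies that $q^0$ and $q^1$ extend to a single pair over $T$. Let $\sY\subset\PP(\sF)$ be its zero scheme. After removing from $T$ finitely many points other than $t_0,t_1$, the map $\sY\ra\PP^2\times T$ is a family of coverings.

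On the two marked fibres $H^1(L)=0$, so all sections of $L$ on these fibres extend to $\sY$. Their products generate $L^2$ along both fibres. By Bertini's theorem, some section of $L^2$ on $\sY$ has a smooth zero divisor on both. After shrinking $T$ again, the associated double cover of $\sY$ is a family of coverings.
\end{proof}

We now give two ways of checking (ii). Both start from an exact sequence of vector bundles
$$0\ra\Theta\ra S\ra Q\ra 0,$$
with $\Theta$ and $Q$ of rank three. As $c_1(S)=4\kappa$, we can write
$$c_1(\Theta)=2\kappa+\theta,\qquad c_1(Q)=2\kappa-\theta.$$
Call $q$ \emph{adapted} if $q_1$ is a nowhere vanishing section of $\Theta(-\nu_1)$ and $q_2$ has nowhere vanishing image in $Q(-\nu_2)$. An adapted pair is pointwise independent, and there is an exact sequence
\begin{equation}\label{ext}
0\ra\sK_Q\ra\sK_q\ra\sK_\Theta\ra 0,
\end{equation}
where $\sK_\Theta=\ker(\Theta^*(\kappa)\ra\hol(\nu_2))$ and $\sK_Q=\ker(Q^*(\kappa)\ra\hol(\nu_1))$. Put $\epsilon=\nu_1-\nu_2\in\{0,1\}$. The Koszul complexes of the two nowhere vanishing sections give resolutions
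\begin{equation}\label{koszul}
\begin{aligned}
&0\ra\hol(\epsilon-\theta)\ra\Theta(-\nu_2-\theta)\ra\sK_\Theta\ra0,\\
&0\ra\hol(\theta-\epsilon)\ra Q(-\nu_1+\theta)\ra\sK_Q\ra0 .
\end{aligned}
\end{equation}

\begin{lemma}\label{criterion}
Assume that $0\leq\theta\leq2$, and that $\Theta(-\nu_2-\theta)$ and $Q(-\nu_1+\theta)$ are globally generated and have no $H^1$. Then every adapted pair satisfies (ii).
\end{lemma}

\begin{proof}
Since $|\epsilon-\theta|\leq 2$, the line bundles in \eqref{koszul} have no $H^2$. So $\sK_\Theta$ and $\sK_Q$ are globally generated and have no $H^1$. By \eqref{ext}, the same holds for $\sK_q$.
\end{proof}

\begin{lemma}\label{asymptotic}
Let $F^0$ be any bundle of rank three on $\PP^2$. Then $F=F^0(m)$ is admissible for all sufficiently large $m$.
\end{lemma}

\begin{proof}
Below, $O(1)$ denotes a quantity bounded independently of $m$. We have $\nu_i=3m/2+O(1)$, so the conditions on $S(-\nu_i)$ hold for large $m$. By Remark \ref{open}, it suffices to find a pointwise independent pair for which $\sK_q$ is $0$-regular. The vanishing $H^2(\sK_q(-2))=0$ follows from \eqref{Kq} for large $m$. It remains to arrange that $H^1(\sK_q(-1))=0$.

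Fix a large integer $c$ and a general map $\Sym^2F^0\ra\hol(c)^3$. It is surjective, because its degeneracy locus has expected codimension four. Let $\Theta^0$ be its kernel, and put $\Theta=\Theta^0(2m)$ and $Q=\hol(2m+c)^3$. We may assume that $\theta=2c_1(F^0)-3c\leq 0$.

Let $x,y,z$ be coordinates on $\PP^2$, and let $n=2m+c-\nu_2=m/2+O(1)$. For large $m$ there is an adapted pair in which $q_1\in H^0(\Theta(-\nu_1))$ is general and $q_2$ maps to $(x^n,y^n,z^n)$. By \eqref{koszul} we have $H^1(\sK_\Theta(-1))=0$. Moreover
$$H^1(\sK_Q(-1))=R_{\nu_1-1},\qquad\text{where}\quad R=\CC[x,y,z]/(x^n,y^n,z^n).$$
So we need the connecting map
$$\partial:H^0(\sK_\Theta(-1))\ra R_{\nu_1-1}$$
to be surjective. Up to sign, it sends $\sigma$ to the class of $\tilde\sigma(q_2)$, where $\tilde\sigma\in H^0(S^*(\kappa-1))$ is a lift of $\sigma$.

Replace $q_2$ by $q_2+\lambda v$, with $v\in H^0(\Theta(-\nu_2))$ and $\lambda\in\CC$. This adds to $\partial$ the map $\sigma\mapsto\lambda\,\sigma(v)$. If $\sigma\mapsto\sigma(v)$ is surjective onto $R_{\nu_1-1}$, then so is the new connecting map, for general $\lambda$.

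Independently of $m$, fix an integer $c'$, a section $\omega$ of $(\wedge^2\Theta^0)^*(c')$, and sections $v_1,v_2$ of $\Theta^0(c')$ with $\omega(v_1,v_2)\neq0$. For every form $p$ of the appropriate degree, which is $m/2+O(1)$, the product $p\cdot\omega(q_1,\cdot)$ is a section of $\sK_\Theta(-1)$. It is therefore enough that multiplication by $f=\omega(q_1,v)$ map onto $R_{\nu_1-1}$.

The ring $R$ is Gorenstein with socle in degree $3n-3$. So this is equivalent to the injectivity of multiplication by $f$ on $R_j$, where
$$j=3n-3-(\nu_1-1)=O(1).$$
Injectivity is an open condition on $(q_1,v)$, and we only have to exhibit one pair satisfying it. Take $q_1=M_1v_1$ and $v=M_2v_2$, where $M_1,M_2$ are monomials of the required degrees whose exponents are all $m/6+O(1)$. For a nonzero form $p$ of degree $j$, the product
$$pf=p\,M_1M_2\,\omega(v_1,v_2)$$
is a nonzero polynomial whose exponents are all at most $m/3+O(1)<n$. Hence it is nonzero in $R$.
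\end{proof}

\section{Deformations to simple tridouble planes}

Here is the main step of the paper.

\begin{thm}\label{key}
Let $F=\hol(b_1)\oplus\hol(b_2)\oplus\hol(b_3)$ with $b_k>0$, and assume that
\begin{equation}\label{balanced}
\max_k b_k\leq\nu_1\leq 2\min_k b_k .
\end{equation}
Then $F$ is admissible and $T(b)=D(F)$.
\end{thm}

We shall find a member of the family \eqref{natural} which is a double structure on a smooth quadruple plane. The passage from double structures to double covers is well known, see Fong \cite{Fo} and Gonz\'alez \cite{Go}. We prove the form of it that we need.

\begin{lemma}\label{ribbon}
Let $W$ be a smooth variety of dimension five, and let $f$ be a section of a bundle $E$ of rank three on $W$. Assume that the zero scheme $C$ of $f$ is supported on a smooth surface $Y$, and has length two at the generic points of $Y$. Put $L=\omega_C|_Y\otimes\omega_Y^{-1}$.

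Then there is a surjection $E|_Y\ra L^2$ with the following property. For every $g\in H^0(W,E)$ there is a flat family $\sX\ra\CC$, finite over $\{f=t^2g\}\subset W\times\CC$ and isomorphic to it over $t\neq0$, whose fibre at $t=0$ is the double cover of $Y$ defined by the image of $g$ in $H^0(L^2)$.
\end{lemma}

\begin{proof}
Let $\sI=I_Y/I_C\subset\hol_C$. The scheme $C$ is a local complete intersection, so it has no embedded points. As $\sI^2$ vanishes generically, $\sI^2=0$. Thus the annihilator of $\sI$ contains $\sI$. The two ideals agree generically and $Y$ is reduced, so they are equal. By duality,
$$\sI=\mathcal{H}om_{\hol_C}(\hol_Y,\hol_C)\cong\omega_Y\otimes\omega_C^{-1}=L^{-1}.$$
The surjection $I_Y/I_Y^2\ra\sI$ makes $L$ a subbundle of the normal bundle $N_{Y/W}$.

Near any point of $Y$ we can therefore choose generators $x_1,x_2,x_3$ of $I_Y$ such that $I_C=(x_1,x_2,x_3^2)$. In a suitable local frame of $E$ we have $f=(x_1,x_2,x_3^2)$. Write $g=(g_1,g_2,g_3)$ in this frame.

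Consider the deformation of $W$ to $N_{Y/W}$, obtained locally from $W\times\CC$ by adjoining the functions $\xi_i=x_i/t$. Let $\sX$ be the closure in it of $\{f=t^2g,\ t\neq0\}$. Locally $\sX$ is given by
$$\xi_1=tg_1,\qquad \xi_2=tg_2,\qquad \xi_3^2=g_3 .$$
Indeed these equations define a family which is flat near $t=0$ and has the required fibres for $t\neq0$. They also show that $\sX$ is finite over $\{f=t^2g\}$.

The fibre at $t=0$ is the double cover $\xi_3^2=g_3|_Y$ inside $L=\{\xi_1=\xi_2=0\}$. This fibre is intrinsically defined, also when $g$ is only a local section. Hence the local maps $g\mapsto g_3|_Y$ glue to a surjection $E|_Y\ra L^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Throughout, $(k,i,j)$ is a cyclic permutation of $(1,2,3)$. Let $\eta_k\in H^0(\PP(F),\hol(\zeta-b_kH))$ be the fibre coordinates. Choose general forms $s_k$ and $r_k$ of degrees $2b_k-\nu_1$ and $\nu_1-b_k$, which are nonnegative by \eqref{balanced}. Put
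$$q_1=s_1\eta_1^2+s_2\eta_2^2+s_3\eta_3^2,\qquad q_2=r_1\eta_2\eta_3+r_2\eta_3\eta_1+r_3\eta_1\eta_2 .$$
These are sections of $S(-\nu_1)$ and $S(-\nu_2)$. Let $Y=Y_q$.

\smallskip
\emph{Step 1: the pair $q$ is good.}

First regard $(s,r)$ as a point of $\CC^6$. Suppose that $s\neq0$, $r\neq0$, and that the two conics have a common component. They are not proportional, so both are singular. Hence some $r_k$ and some $s_l$ vanish. On each of these nine linear subspaces of codimension two, the general pair has no common component. So the intersection is finite outside a subset of codimension at least three in $\CC^6$.

On $\CC^6\times\PP^2$, the differential $dq_1$ has a nonzero component in the $s$-directions everywhere, while $dq_2$ has none. So $\{q_1=q_2=0\}$ is smooth wherever $dq_2\neq0$. At a point of this scheme where $dq_2=0$, the point $\eta$ is the $k$-th coordinate point for some $k$, and $r_i=r_j=s_k=0$. This is again a condition of codimension three on $(s,r)$.

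General forms $s_k,r_k$ on $\PP^2$ avoid both bad sets. Generic smoothness, applied to the universal family of such forms, now gives (i).

For (ii), take $\Theta=\bigoplus\hol(2b_k)$ and $Q=\bigoplus\hol(b_i+b_j)$. Then $\theta=0$ and $q$ is adapted. Every summand of $S$ has degree at least $\nu_1$, so Lemma \ref{criterion} applies. For the same reason $F$ is admissible.

\smallskip
\emph{Step 2: an embedding of $Y$ in the total space $W$ of $F$.}

Over a point where all $r_k$ and $s_k$ are nonzero, no $\eta_k$ vanishes on $Y$. Indeed, if $\eta_k=0$, then $q_2=0$ forces a second coordinate to vanish, and then $q_1\neq0$. So we can define on $Y$
$$u_k=r_k/\eta_k,\qquad p_k=s_k\eta_k^2,\qquad y_k=s_k\eta_k(u_i-u_j).$$
The $u_k$ are rational sections of $\hol_Y(\nu_1H-\zeta)$, and $y_k$ is a rational section of $\hol_Y(b_kH)$. The equations of $Y$ become
\begin{equation}\label{sums}
p_1+p_2+p_3=0,\qquad u_1+u_2+u_3=0 .
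\end{equation}

We claim that the $y_k$ are regular. By symmetry it is enough to treat $s_1\eta_1u_2$. The section $\eta_1u_2=-r_1-\eta_1u_3$ is regular where $\eta_2\neq0$ or $\eta_3\neq0$. Where $\eta_1\neq0$, the section $\eta_3u_2=-r_3-\eta_3u_1$ is regular, and hence so is
$$s_1\eta_1u_2=-\big(s_2\eta_2r_2+s_3\eta_3\cdot\eta_3u_2\big)/\eta_1 .$$

Over a general point of $\PP^2$, the map $u=(u_1:u_2:u_3)$ identifies the fibre of $Y$ with four distinct points of the line $u_1+u_2+u_3=0$. There
$$y_k=s_kr_k\,(u_i-u_j)/u_k .$$
Consider a linear relation among $1,y_1,y_2,y_3$ on this fibre. After multiplication by $u_1u_2u_3$ it gives a cubic form on the line with four zeros, so it holds identically on the line. The three functions $(u_i-u_j)/u_k$ have distinct poles, so the relation is trivial.

Thus $(1,y_1,y_2,y_3):\hol\oplus F^*\ra\pi_*\hol_Y$ is generically an isomorphism. By \eqref{push} the two bundles have the same determinant, so it is an isomorphism. Therefore $w_k=y_k$ defines a closed embedding $Y\subset W$ over $\PP^2$.

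\smallskip
\emph{Step 3: a member of \eqref{natural} which is a double structure on $Y$.}

Put $\gamma_k=s_kr_k^2$. On $Y$ we have $\gamma_k=p_ku_k^2$ and $r_ky_k=p_ku_k(u_i-u_j)$. Using \eqref{sums}, we compute
\begin{align*}
r_iy_i-r_jy_j&=p_iu_i(u_i+2u_j)+p_ju_j(2u_i+u_j)=\gamma_i+\gamma_j-2p_ku_iu_j,\\
y_k^2&=s_kp_k(u_i-u_j)^2=s_k(\gamma_k-4p_ku_iu_j).
\end{align*}
Eliminating $p_ku_iu_j$, we see that $Y$ lies in the zero scheme $C\subset W$ of
$$ f_k=w_k^2-2s_k(r_iw_i-r_jw_j)-s_k(\gamma_k-2\gamma_i-2\gamma_j)\qquad(k=1,2,3).$$
These equations have the form \eqref{natural}. So $C$ is finite and flat of degree eight over $\PP^2$.

On $Y$ we have
$$\sum_{k=1}^3\frac{u_k^2}{s_k}\,\frac{\partial f_k}{\partial w_1}=2r_1u_1(u_2-u_3)+2r_1u_2^2-2r_1u_3^2=0 .$$
By cyclic symmetry the same holds for $w_2$ and $w_3$. So the matrix $(\partial f_k/\partial w_l)$ is singular along $Y$. A general fibre of $C$ thus has length at least two at each of the four points of $Y$ in it. Its total length is eight, so these lengths equal two and there are no other points. By flatness, $C$ is supported on $Y$, and it has length two at the generic points of $Y$.

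\smallskip
\emph{Step 4: conclusion.}

Apply Lemma \ref{ribbon} with $E=\bigoplus\hol_W(2b_k)$. By adjunction, $\omega_{C/\PP^2}=\hol_C(\kappa H)$. So by \eqref{omega} the line bundle of that lemma is $L=\hol_Y(\kappa H-\zeta)$.

Take for $g$ a general triple of forms of degrees $2b_k$ on $\PP^2$. Such triples generate $E$, so the image of $g$ in $H^0(L^2)$ has a smooth zero divisor. The family $\sX$ is finite over $\PP^2\times\CC$, and its fibre at $t=0$ is a smooth surface in the class $D(F)$. The nearby fibres $\{f=t^2g\}$ are then smooth and of the form \eqref{natural}, so they belong to $T(b)$.
\end{proof}

\section{Proof of the main theorems}

It remains to join two split bundles. We use the Serre construction and degenerations of bundles of rank two, of the kind studied by Str{\o}mme \cite{St}.

\begin{lemma}\label{bundles}
Let $a,a'$ be triples of integers with the same sum and the same sum of squares. Then $\bigoplus\hol(a_k)$ and $\bigoplus\hol(a'_k)$ are joined by a chain of at most three families of vector bundles on $\PP^2$, each parametrized by a nonempty open subset of the affine line.
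\end{lemma}

\begin{proof}
Order both triples decreasingly, and assume that they are different. The polynomials $P=\prod(T-a_k)$ and $P'=\prod(T-a'_k)$ differ by a nonzero constant, and we may assume that $P'-P>0$. Then
$$a_1>a_1'\geq a_2'>a_2\geq a_3>a_3'.$$
Define positive integers
$$\alpha=a_3-a_3',\quad\beta=a_2-a_3',\quad\alpha'=a_1-a_2',\quad\beta'=a_1-a_1'.$$
The equality $P'(a_1)=-P(a_3')$ gives $\alpha\beta=\alpha'\beta'$. Put $u=\alpha'+\beta'$. After a common twist we may assume that $a_1=u$. The equality of the sums then gives
$$a=(u,-\alpha,-\beta),\qquad a'=(\alpha',\beta',-\alpha-\beta).$$
We shall pass through bundles $N\oplus\hol(-\alpha-\beta)$, where $N$ is a locally free extension
\begin{equation}\label{serre}
0\ra\hol(u)\ra N\ra I_\Gamma\ra0
\end{equation}
and $\Gamma\subset\PP^2$ is a reduced set of $\alpha\beta$ points.

\emph{First family.} Let $f,g,h$ be general forms of degrees $\alpha$, $\beta$, $u+\alpha+\beta$. Take the cokernel of
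$$\hol(-\alpha-\beta)\xrightarrow{(h,\,g,\,-f,\,t)}\hol(u)\oplus\hol(-\alpha)\oplus\hol(-\beta)\oplus\hol(-\alpha-\beta).$$
For $t\neq0$ it is $\bigoplus\hol(a_k)$. For $t=0$ it is $N\oplus\hol(-\alpha-\beta)$, with $N$ as in \eqref{serre} and $\Gamma=\{f=g=0\}$.

\emph{Second family.} Let $f',g',h'$ be general forms of degrees $\alpha',\beta',u$. Take the cohomology bundle of the monad
$$\hol\xrightarrow{(f',\,g',\,t,\,h')}\hol(\alpha')\oplus\hol(\beta')\oplus\hol\oplus\hol(u)\xrightarrow{(g',\,-f',\,h',\,-t)}\hol(u).$$
For $t\neq0$ it is $\hol(\alpha')\oplus\hol(\beta')$. For $t=0$ the kernel of the second map is $G\oplus\hol(u)$, where $G$ has rank two and trivial determinant. The section $(f',g',0)$ of $G$ has cokernel $I_{\Gamma'}$, where $\Gamma'=\{f'=g'=0\}$. So the cohomology bundle $N'$ at $t=0$ is an extension \eqref{serre} for $\Gamma'$. We add $\hol(-\alpha-\beta)$ to this family.

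\emph{Third family.} The sets $\Gamma$ and $\Gamma'$ have the same cardinality. So there is an open subset $T\subset\CC$ containing $0$ and $1$, and a disjoint union of sections $\tilde\Gamma\subset\PP^2\times T$ with fibres $\Gamma$ at $0$ and $\Gamma'$ at $1$. The sheaf $\hol(u)$ has no $H^1$ or $H^2$ on $\PP^2\times T$. Hence $\mathrm{Ext}^1(I_{\tilde\Gamma},\hol(u))$ is the space of sections of a line bundle on the affine curve $\tilde\Gamma$. Choose a section which restricts to the classes of $N$ and $N'$. It does not vanish over $0$ or $1$, so after shrinking $T$ it vanishes nowhere. The corresponding extension is a vector bundle joining $N$ to $N'$. Again we add $\hol(-\alpha-\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Twist the families of Lemma \ref{bundles} by $\hol(m)$. For large $m$, the finitely many bundles at their ends are admissible by Lemma \ref{asymptotic}, and $b,b'$ satisfy \eqref{balanced}. Theorem \ref{key} and Proposition \ref{invariance} give
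$$T(b)=D\big(\textstyle\bigoplus\hol(b_k)\big)=D\big(\bigoplus\hol(b'_k)\big)=T(b').$$
This proves (1), and (2) follows from Proposition \ref{reduction}.

Now consider the triples $(0,3,3)$ and $(1,1,4)$, and let $m\geq13$. Then $\kappa=3m+6$, and
\begin{equation}\label{numbers}
\nu_1\geq m+4,\qquad 2m-\nu_1\geq2,\qquad 2m-\nu_2\geq4 .
\end{equation}
In particular \eqref{balanced} holds for both triples, so both split bundles are admissible.

In Lemma \ref{bundles} we have $\alpha=\beta=\alpha'=\beta'=1$, and we can take $\Gamma=\Gamma'=\{x=y=0\}$. The space of extensions \eqref{serre} is then one-dimensional, so $N\cong N'$ and the third family is not needed. We only have to show that $F=(M\oplus\hol)(m)$ is admissible, where $M=N(2)$ has the resolution
$$0\ra\hol\xrightarrow{(z^4,\,y,\,-x)}U\ra M\ra0,\qquad U=\hol(4)\oplus\hol(1)^2 .$$

From this sequence and from $0\ra U\ra\Sym^2U\ra\Sym^2M\ra0$, we see that $M$ is $(-1)$-regular and $\Sym^2M$ is $(-2)$-regular. So
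$$S(-2m)=\Sym^2M\oplus M\oplus\hol$$
is $0$-regular, and the conditions on $S(-\nu_i)$ hold.

The square of the map $M\ra I_\Gamma(2)$, together with $z^4$, defines a surjection $\Sym^2M\oplus\hol\ra\hol(4)$. Let $\Theta^0$ be its kernel. After twisting by $\hol(1)$, the map on global sections is onto, because the ideal $(x^2,xy,y^2,z^4)$ contains all quintics. Hence $H^1(\Theta^0(1))=0$. Also $H^2(\Theta^0)=0$, so $\Theta^0$ is $2$-regular.

Put $\Theta=\Theta^0(2m)$, so that $Q=(M\oplus\hol(4))(2m)$. We have $c_1(\Theta^0)=18-4=14$, and therefore $\theta=2$. By \eqref{numbers}, the bundles $\Theta(-\nu_1)$, $\Theta(-\nu_2-2)$ and $Q(-\nu_1+2)$ are $0$-regular. Since $\Theta(-\nu_1)$ and $S(-\nu_2)$ are globally generated, general sections of them form an adapted pair. By Lemma \ref{criterion} and Remark \ref{open}, $F$ is admissible.
\end{proof}

To a multidegree $d$ we attach the polynomial $[d]=\sum_i s^{d_i}\in\ZZ[s]$. For $m\geq13$, let $b=(m,m+3,m+3)$ and $b'=(m+1,m+1,m+4)$. The \emph{$m$-th move} replaces a subsequence $(2b,b')$ of a multidegree by $(2b',b)$, or conversely. By Theorem \ref{main} it preserves the deformation type. It changes $[d]$ by $\pm(\xi_m(s^2)-\xi_m(s))$, where
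$$\xi_m=[b]-[b']=s^m(1-s)^3(1+s).$$

\begin{proof}[Proof of Corollary \ref{many}]
Concatenate the sequences $(2b,b')$ for $m=13,\dots,12+k$, and apply any subset of the $k$ corresponding moves. The polynomials $\xi_m(s^2)-\xi_m(s)$ have different degrees, so they are linearly independent. We thus obtain $2^k$ different multidegrees with the same deformation type.

By Sernesi's theorem each of them gives an irreducible open subset of the moduli space. These subsets are disjoint. Indeed the canonical class is a positive multiple of the hyperplane class and the Picard group has no torsion. So the surface determines its homogeneous coordinate ring, and hence its multidegree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
On $X(d)$ the hyperplane class $H$ is primitive, by the Lefschetz theorem, and
$$K=\Big(\sum(d_i-1)-3\Big)H,\qquad H^2=\prod d_i,$$
$$K^2-2c_2=\Big(3-\sum(d_i^2-1)\Big)H^2 .$$
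The divisibility of $K$ and the Chern numbers are deformation invariants. Applying this to $X(d,e)$ and $X(d',e)$ shows that (2) implies (1).

Assume (1). For $j\geq 0$ we have $s^{2^jn}-s^n=\phi(s^2)-\phi(s)$, where $\phi=\sum_{0\leq i<j}s^{2^in}$ and $\phi(1)=j$. Summing such identities with signs gives
$$[d]-[d']=\xi(s^2)-\xi(s),\qquad \xi\in s^{13}\ZZ[s],$$
with $\xi(1)=\sum\log_2(d_i/d_i')=0$. Apply the operator $s\,d/ds$ once, and then twice, and set $s=1$. The other two equalities in (1) show that $\xi$ has at least a triple zero at $s=1$.

Next set $s=-1$. Since $d$ and $d'$ have the same length and the same number of odd entries, we get $\xi(-1)=\xi(1)=0$. So $\xi$ is divisible by $s^{13}(1-s)^3(1+s)$ in $\ZZ[s]$. It is therefore a finite sum of terms $\pm\xi_m$ with $m\geq13$.

For each term $+\xi_m$ take the sequence $(2b,b')$, and for each term $-\xi_m$ take $(2b',b)$. Let $e$ be the concatenation of all these sequences. Applying the corresponding moves turns $e$ into a sequence $e'$ with $[e]-[e']=[d]-[d']$. Thus $X(d,e)$ is deformation equivalent to $X(d,e')$, and $(d,e')$ is a permutation of $(d',e)$.
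\end{proof}

\begin{remark}
Let $Z=A$ be an Abelian variety of dimension eight, with $H$ ample and globally generated, and take $b,b'$ as in the $m$-th move. The surfaces $X=X_A(2b,b')$ and $X'=X_A(2b',b)$ are deformation equivalent, and both are embedded by their Albanese maps. No irreducible family contains both.

To see this, consider a general line bundle $\mathcal M$ on $A$ which is algebraically equivalent to $(m+1)H$. The Koszul complex shows that all its sections on $X$ and on $X'$ come from $A$, and that
$$h^0(X,\mathcal M)=\chi(A,\mathcal M),\qquad h^0(X',\mathcal M)=\chi(A,\mathcal M)-\chi(A,H).$$
On both surfaces, $c_1(\mathcal M)$ is the same rational multiple of the canonical class. Hence $\mathcal M$ and all its sections follow the Albanese variety under small deformations of the surface. So the generic value of $h^0$, on line bundles of this class, is constant near $X$ and constant near $X'$. In an irreducible family the two constants would coincide.
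\end{remark}

\section{Final questions}

Our moves preserve the odd parts of the degrees and the number of odd degrees, so Theorem \ref{stable} is not a complete classification. Does condition (1) of that theorem imply condition (2) for any two multidegrees of the same length?

A second question is whether the multidegree is a deformation invariant in dimension at least three. Our construction does not extend, since on $\PP^3$ the Chern classes of a split bundle of rank three determine its summands. A positive answer would seem to require control of all smooth limits of complete intersections. Even for hypersurfaces of prime degree this is Mori's question, see \cite{OS} and \cite{DLT}, which the present paper does not address.

\end{document}
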